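\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\allowdisplaybreaks

\begin{document}

\title[Undecidability of analytic hypoellipticity]{On the undecidability of the analytic hypoellipticity for sums of squares}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35H10, 35H20, 35B65, 03D35}

\begin{abstract}
We prove that no algorithm decides whether a H\"ormander sum of squares of polynomial vector fields is analytic hypoelliptic. This is already so within a one parameter family of step two operators having the same symplectic characteristic manifold and the same Poisson--Treves stratification. In another such family, analytic hypoellipticity holds for almost every value of the parameter and fails for every rational value. Hence the Treves conjecture cannot be replaced by any effective criterion, nor by any semialgebraic condition on the coefficients.
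\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Tr99} F.~Treves proposed a criterion for the analytic regularity of the solutions of $Pu=f$, where
$$
P=-\sum_{j=0}^{J}X_j^2
$$
and the $X_j$ are real vector fields with analytic coefficients in an open set $\Omega\subset\R^n$, subject to H\"ormander's condition:
\begin{itemize}
\item[\textbf{(H)}] the $X_j$ and their iterated commutators span the tangent space at every point.
\end{itemize}
He stratified the characteristic variety by means of the Poisson brackets of the symbols and of the rank of the symplectic form. His conjecture was that $P$ is analytic hypoelliptic exactly when all the strata are symplectic.

For $s\geq1$, the Gevrey class $G^s(U)$ consists of the smooth functions whose derivatives of order $j$ are bounded by $C^{j+1}j!^s$ on each compact subset of $U$. We call $P$ $G^s$-hypoelliptic in $\Omega$ if every distribution $u$ on an open set $U\subset\Omega$ with $Pu\in G^s(U)$ lies in $G^s(U)$. The case $s=1$ is analytic hypoellipticity.

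Condition (H) gives $C^\infty$ hypoellipticity, \cite{H67}. If commutators of length two suffice, it gives $G^2$-hypoellipticity, \cite{DZ}, \cite{ABC}. The examples of Baouendi and Goulaouic, \cite{BG}, and of M\'etivier, \cite{M81}, show that the index $2$ cannot be lowered in general. On the other hand Treves, \cite{Tr78}, and Tartakoff, \cite{Ta80}, proved analytic hypoellipticity when the symbol vanishes exactly to order two on a symplectic manifold. Chinni, \cite{Ch}, determined the sharp Gevrey index for a generalization of the M\'etivier operator, in agreement with the conjecture; see \cite{BM26} for recent work in two variables.

Albano, Bove and Mughetti, \cite{ABM}, \cite{BM17}, disproved the conjecture by exhibiting operators with symplectic strata that are not analytic hypoelliptic. This left open the main question of the subject, surveyed in \cite{BM20}: which condition on the vector fields plays, in the analytic category, the role of (H)? A counterexample excludes only one candidate, and one could hope that a finer stratification would give the answer.

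We show that no such stratification can be computed from the vector fields. Recall that a set of integers is recursively enumerable if some algorithm lists its elements, and that for some of these sets no algorithm decides membership.

\begin{theorem}\label{Th1}
Let $S$ be a recursively enumerable set of positive integers and let $1<s<2$. There are an integer $n$ and vector fields $X',X_0,\dots,X_J$ on $\R^n$, whose coefficients are polynomials over $\Z$, such that the operators
\begin{equation}\label{Pk}
P_\kappa=-(X_0+\kappa X')^2-\sum_{j=1}^JX_j^2
\end{equation}
have the following properties for every real $\kappa>0$.
\begin{itemize}
\item[i)] Condition \textup{(H)} holds with commutators of length at most two. The characteristic variety is a symplectic manifold independent of $\kappa$, and it is the only Poisson--Treves stratum.
\item[ii)] If $\kappa\notin S$, then $P_\kappa$ is analytic hypoelliptic in $\R^n$.
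\item[iii)] If $\kappa\in S$, then $P_\kappa u=0$ has a smooth solution near the origin which is not of class $G^s$ in any neighborhood of the origin.
\end{itemize}
In particular, for a suitable $S$, no algorithm decides for which positive integers $\kappa$ the operator $P_\kappa$ is analytic hypoelliptic near the origin.
\end{theorem}

The second result does not involve computability. It shows that local analytic regularity can depend on small divisors.

\begin{theorem}\label{Th2}
There is a family of the form \eqref{Pk}, $\kappa\in\R$, satisfying \textup{i)}, such that $P_\kappa$ is analytic hypoelliptic in $\R^n$ for almost every $\kappa$ and for every irrational algebraic $\kappa$. The set of those $\kappa$ for which $P_\kappa$ is analytic hypoelliptic near the origin is meagre and contains no rational number.
\end{theorem}

Both theorems come from a construction that transfers the dynamics of a polynomial vector field to the regularity of a sum of squares. Let $V=\sum_{l=1}^mV_l(v)\partial_{v_l}$ be a real, divergence free, polynomial vector field on $\R^m$, $m\geq2$. Fix integers $d\geq1$ with $\deg V_l\leq d$, $b\geq5$, $k\geq1$ and $r\geq2$. We use the variables
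$$
q=(q_0,\dots,q_m),\quad p=(p_{lj})_{0\leq l\leq m,\ j=1,2},\quad t\in\R^r,\quad y\in\R^2,
$$
and we write $x=(q,p,t)$, $\varrho=|q|^2+|p|^2$. Put
$$
\widetilde V=\sum_{l=1}^mq_0^{d+1}V_l\Big(\frac{q_1}{q_0},\dots,\frac{q_m}{q_0}\Big)\partial_{q_l},\qquad
X=\widetilde V+q_0^{d+b}\partial_{y_2},
$$
$$
Y_l=\partial_{q_l}+p_{l1}\partial_{y_1}+p_{l2}\partial_{y_2},\qquad 0\leq l\leq m.
$$
The field $\widetilde V$ is polynomial and divergence free. In the coordinates $q_0$ and $v=(q_1,\dots,q_m)/q_0$ it equals $q_0^dV$. Denoting by $\mathfrak p_h$ the $h$-th prime, we define $P_V=A+H$, where
\begin{equation}\label{PV}
A=-X^2-\sum_{l=0}^mY_l^2-\Delta_p-\varrho^{2k}\Delta_y,\qquad
H=-\Delta_t-\sum_{h=1}^r\mathfrak p_ht_h^2\,\Delta_y.
\end{equation}
This is a formally self-adjoint sum of squares, the field $t_h\partial_{y_j}$ being repeated $\mathfrak p_h$ times. If $(\xi,\eta)$ are dual to $(x,y)$, then
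\begin{equation}\label{char}
\Char P_V=\{x=0,\ \xi=0,\ \eta\neq0\},\qquad [\partial_{p_{0j}},Y_0]=\partial_{y_j}.
\end{equation}
So $P_V$ has property i) of Theorem \ref{Th1}, whatever $V$ is.

\begin{theorem}\label{Th3}
\begin{itemize}
\item[i)] Assume that there is a real function $g\in C^2(\R^m)$ such that
\begin{equation}\label{time}
Vg=1,\qquad |\partial^\alpha g(v)|\leq C(1+|v|)^{b-5}\quad\text{for }|\alpha|\leq2 .
\end{equation}
Then $P_V$ is analytic hypoelliptic in the whole space.
\item[ii)] Assume that $V$ has a nonconstant periodic orbit whose Floquet multipliers all equal $1$. Put
$$
c=2d+(m+1)(b+1),\qquad s_*=\Big(2-\frac1r\Big)\frac{k}{k+c},
$$
and assume that $k\geq3(c+1)$, so that $s_*>1$. Then for $1<s<s_*$ the equation $P_Vu=0$ has a smooth solution near the origin which is not of class $G^s$ in any neighborhood of the origin.
\end{itemize}
\end{theorem}

The field $X$ follows the orbits of $V$ while pushing in the direction $y_2$. A function $g$ as in \eqref{time}, which we call a time function, removes the push by a change of variables. Along a periodic orbit the push accumulates.

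We add some comments on these statements.
\begin{itemize}
\item[(a)] Every $P_\kappa$ is $G^2$-hypoelliptic, and $s$ is arbitrarily close to $2$ in Theorem \ref{Th1}. Thus no algorithm can even distinguish the operators with optimal Gevrey index $1$ from those with index almost $2$.
\item[(b)] The analytic hypoelliptic sums of squares with polynomial coefficients over $\Z$ do not form a recursively enumerable set. So no effectively verifiable list of sufficient conditions is exhaustive. Theorem \ref{Th2} also excludes conditions, effective or not, that are semialgebraic or subanalytic in the coefficients, since these define locally finite unions of points and intervals on the line $\R_\kappa$.
\item[(c)] In Section \ref{S5} we associate to each polynomial $Q$ over $\Z$ an operator that is analytic hypoelliptic if and only if $Q$ has no integer zero. By \cite{DMR}, one of these operators is analytic hypoelliptic if and only if the Riemann hypothesis holds. If ZFC is consistent, another one is analytic hypoelliptic, but not provably so in ZFC.
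\item[(d)] Our dimensions are large and our fields do not have constant rank. We make no claim in low dimension or for constant rank. Nor do we exclude transcendental criteria, such as the inequality of \cite{M80} or the phase space metric proposed in \cite{C}.
\end{itemize}

The closest earlier work is \cite{ABM}, from which we take the idea of using an auxiliary oscillator to hide degenerate behavior behind a symplectic stratum. The role of curves that only approach the characteristic variety was pointed out by Christ, \cite{C}. Closed curves lying in that variety were studied by Hanges, \cite{Ha}. Small divisors are classical in the \emph{global} theory, \cite{GW}. Testing integrality by means of $Q^2+\sum\sin^2\pi a_j$ goes back to Richardson, \cite{Ri}; for a recent undecidability result on polynomial vector fields see \cite{SLL}. Other borrowed techniques are credited where they are used.

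The paper is arranged as follows. Section \ref{S2} constructs approximate eigenfunctions of $A$ near a periodic orbit. Section \ref{S3} deduces from them the existence of a singular solution, and Section \ref{S4} proves the regularity statement of Theorem \ref{Th3}. Section \ref{S5} encodes Diophantine equations in $V$ and proves Theorems \ref{Th1} and \ref{Th2}. The Appendix contains the auxiliary lemmas. We write $f\asymp g$ when $f/g$ lies between two positive constants, and $D=-i\partial$.

\section{Approximate eigenfunctions of the operator $A$}\label{S2}

Let $\eta=(\lambda,\zeta)$, with $\lambda>0$ and $\zeta\in\C$. Replacing $\partial_y$ by $i\eta$ in $A$ gives the following elliptic operator in the variables $(q,p)$:
\begin{equation}\label{Aeta}
A_\eta=X_\zeta^2+\sum_{l=0}^m(D_{q_l}+\lambda p_{l1}+\zeta p_{l2})^2-\Delta_p+(\lambda^2+\zeta^2)\varrho^{2k},
\end{equation}
where $X_\zeta=-i\widetilde V+\zeta q_0^{d+b}$. Let $B$ be the unit ball $\{\varrho<1\}$. We show that a periodic orbit carries an approximate eigenfunction whose eigenvalue moves quickly with $\zeta$. The construction is a rough version of a beam along a stable orbit, cf.\ \cite{Ra}.

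\begin{proposition}\label{quasi}
Assume the hypotheses of Theorem \ref{Th3} \textup{ii)}. For large $\lambda$ put
$$
\delta=\lambda^{-\frac1{2k}},\qquad\gamma=\delta^{c-k}.
$$
There are $\Psi\in C_0^\infty(B)$, with $\|\Psi\|_{L^2}=1$, and a real polynomial $E(\zeta)$, both depending on $\lambda$, such that, uniformly for $0\leq\zeta\leq1$,
$$
E(\zeta)\asymp\lambda,\qquad E'(\zeta)\asymp\gamma,\qquad\|(A_\eta-E(\zeta))\Psi\|_{L^2}\leq C\delta\gamma .
$$
\end{proposition}

\begin{proof}
Let $T$ be the period. By Lemma \ref{floquet} there are coordinates $(\vartheta,\sigma)\in(\R/T\Z)\times\R^{m-1}$ near the orbit in which
\begin{equation}\label{normal}
V=(1+O(|\sigma|))\partial_\vartheta+(\mathsf N\sigma+O(|\sigma|^2))\cdot\partial_\sigma,
\end{equation}
with $\mathsf N$ constant and strictly upper triangular. Put $\epsilon=\delta^{b+1}$, and let $\nu$ be the least element of $2\pi T^{-1}\Z$ with $\nu\geq\delta^{1-k}\epsilon^m$. Since $k\geq3(c+1)$, we have
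\begin{equation}\label{sizes}
\nu\asymp\delta\epsilon^m\lambda^{1/2},\qquad\nu\geq\epsilon^{-m},\qquad\delta^{2d+b}\nu\asymp\gamma,\qquad\lambda^{1/3}\leq\delta\gamma .
\end{equation}
Define
$$
\mu(\zeta)=\delta^d(\nu+\delta^b\zeta),\qquad E(\zeta)=(m+1)\lambda+\mu(\zeta)^2 .
$$
The assertions on $E$ and $E'$ follow from \eqref{sizes}.

\smallskip
\emph{Step 1: the variables $q$.} Introduce coordinates $(\vartheta,\omega)$, $\omega=(\omega_0,\dots,\omega_{m-1})$, by
$$
q_0=\delta(1+\nu^{-1}\epsilon\omega_0),\qquad\sigma_j=\nu^{-1}\epsilon^j\omega_j,\quad1\leq j\leq m-1,
$$
where $(\vartheta,\sigma)$ are the coordinates of the point $v=(q_1,\dots,q_m)/q_0$. Call a function of $(\vartheta,\omega)$ \emph{bounded} if each of its derivatives is bounded on $|\omega|\leq1$, uniformly in $\lambda$ and $\zeta\in[0,1]$.

By \eqref{normal}, $V\omega_j$ is the sum of $\sum_{j'>j}\mathsf N_{jj'}\epsilon^{j'-j}\omega_{j'}$ and of $\nu^{-1}\epsilon^{2-j}$ times a bounded function. Since $\nu\geq\epsilon^{-m}$, it is $\epsilon$ times a bounded function. Hence, with bounded $\beta,\beta_j$,
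\begin{equation}\label{Vscaled}
\begin{gathered}
\widetilde V=\delta^d\Big((1+\nu^{-1}\epsilon\beta)\partial_\vartheta+\epsilon\sum_{j=1}^{m-1}\beta_j\partial_{\omega_j}\Big),\\
q_0^{d+b}=\delta^{d+b}(1+\nu^{-1}\epsilon\beta_0).
\end{gathered}
\end{equation}

Let $\mathcal S$ be the space of the families $e^{i\nu\vartheta}f(\vartheta,\omega)$ with $f$ smooth, bounded and supported in $|\omega|\leq1$. Fix a nonzero $f_0\in C_0^\infty(\{|\omega|<1\})$ and put $\phi=e^{i\nu\vartheta}f_0(\omega)$. Then
\begin{equation}\label{S}
\partial_{q_l}\mathcal S\subset\epsilon\lambda^{1/2}\mathcal S,\qquad
(X_\zeta-\mu)\mathcal S\subset\delta^d\mathcal S,\qquad
(X_\zeta-\mu)\phi\in\delta^d\epsilon\,\mathcal S .
\end{equation}
The last two relations follow from \eqref{Vscaled}; the gain in the third comes from $\partial_\vartheta f_0=0$. For the first, $\delta\partial_{q_l}$ is a combination with bounded coefficients of $\partial_\vartheta$, $\nu\epsilon^{-1}\partial_{\omega_0}$ and the $\nu\epsilon^{-j}\partial_{\omega_j}$, while $\delta^{-1}\nu\epsilon^{1-m}\asymp\epsilon\lambda^{1/2}$.

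On $|\omega|\leq1$ the measure $dq$ is uniformly comparable to a constant multiple of $d\vartheta\,d\omega$. So each family in $\mathcal S$ has $L^2$ norm $O(\|\phi\|)$.

\smallskip
\emph{Step 2: the variables $p$.} Write $p'=(p_{l1})_l$ and $p''=(p_{l2})_l$. Let $\mathcal T$ be the space of the finite sums of families
$$
f(q)\,(\lambda^{1/2}p')^\alpha e^{-\lambda|p'|^2/2}\chi(\lambda^{1/6}p''),\qquad f\in\mathcal S,\quad\chi\in C_0^\infty,
$$
with $\alpha$ and $\chi$ independent of $\lambda$. Fix a nonzero $\chi_0\in C_0^\infty$ and set
$$
\Gamma=e^{-\lambda|p'|^2/2}\chi_0(\lambda^{1/6}p''),\qquad
\Psi_0=\sum_{|\alpha|\leq2k}\frac{(ip')^\alpha}{\alpha!}\,\partial_q^\alpha\phi\;\Gamma .
$$
By \eqref{S}, the term of index $\alpha$ lies in $\epsilon^{|\alpha|}\mathcal T$. Hence $\|\Psi_0\|\asymp\|\phi\Gamma\|$, and each family in $\mathcal T$ has norm $O(\|\Psi_0\|)$.

Put $K_l=\partial_{p_{l1}}+D_{q_l}+\lambda p_{l1}$. Since
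$$
K_l^*K_l=D_{p_{l1}}^2+(D_{q_l}+\lambda p_{l1})^2-\lambda,
$$
we have
$$
A_\eta-E=(X_\zeta^2-\mu^2)+\sum_lK_l^*K_l+W,
$$
where
$$
W=\sum_l\big(2\zeta p_{l2}(D_{q_l}+\lambda p_{l1})+\zeta^2p_{l2}^2\big)-\Delta_{p''}+(\lambda^2+\zeta^2)\varrho^{2k}.
$$
We treat the three terms in turn.

The operator $X_\zeta$ acts only on $q$. Apply the third relation in \eqref{S} to the term $\alpha=0$ of $\Psi_0$, and the second relation to the other terms. This gives $(X_\zeta-\mu)\Psi_0\in\delta^d\epsilon\,\mathcal T$. Moreover $(X_\zeta+\mu)\mathcal T\subset\delta^d\nu\,\mathcal T$. Thus
$$
(X_\zeta^2-\mu^2)\Psi_0\in\delta^{2d}\epsilon\nu\,\mathcal T=\delta\gamma\,\mathcal T .
$$

Next, $K_l(\varphi\Gamma)=\Gamma(\partial_{p_{l1}}-i\partial_{q_l})\varphi$ for any function $\varphi$. So the sum defining $\Psi_0$ telescopes:
$$
K_l\Psi_0=-i\sum_{|\alpha|=2k}\frac{(ip')^\alpha}{\alpha!}\,\partial_q^\alpha\partial_{q_l}\phi\;\Gamma\in\lambda^{1/2}\epsilon^{2k+1}\mathcal T .
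$$
As $K_l^*\mathcal T\subset\lambda^{1/2}\mathcal T$ and $\lambda\epsilon^{2k+1}\leq1$, we get $K_l^*K_l\Psi_0\in\mathcal T$.

Finally, the operators $p_{l2}$, $D_{q_l}+\lambda p_{l1}$, $\Delta_{p''}$ and $\varrho$ map $\mathcal T$ into $\lambda^{-1/6}\mathcal T$, $\lambda^{1/2}\mathcal T$, $\lambda^{1/3}\mathcal T$ and $\delta^2\mathcal T$ respectively. For $\varrho$ we used $\lambda^{-1/6}\leq\delta$. Since $\lambda^2\delta^{4k}=1$, it follows that $W\Psi_0\in\lambda^{1/3}\mathcal T$.

By \eqref{sizes} we conclude that $\|(A_\eta-E)\Psi_0\|\leq C\delta\gamma\|\Psi_0\|$. Multiply $\Psi_0$ by a fixed cutoff function of $p'$, equal to $1$ near $0$ and supported in $|p'|<1/2$. This introduces only exponentially small relative errors. After normalization we obtain $\Psi$.
\end{proof}

\section{Turning approximate eigenfunctions into a singular solution}\label{S3}

The error in Proposition \ref{quasi} gains only a small power of $\lambda$, whereas a direct construction of a singular solution requires exponential accuracy. The operator $H$ bridges this gap. Its spectrum is so dense that resolvent bounds for $A_\eta+H_\eta$ control rapidly oscillating functions of $A_\eta$.

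We give $A_\eta$ the domain $\mathcal D=H^2(B)\cap H_0^1(B)$, and $\|\cdot\|$ denotes the norm of $L^2(B)$. For real $\zeta$ the operator $A_\eta$ is self-adjoint and nonnegative. For any $\zeta,z\in\C$, the operator $A_\eta+z\colon\mathcal D\to L^2(B)$ is Fredholm of index zero. For $|\zeta|<\lambda$ put
$$
[\eta]=(\lambda^2+\zeta^2)^{1/2},\qquad
\mathcal L=\Big\{\sum_{h=1}^r\sqrt{\mathfrak p_h}\,(2n_h+1):n_h\in\Z,\ n_h\geq0\Big\}.
$$
Given $0<\theta<1$ and $\lambda_0>1$, consider the estimate
\begin{equation}\label{E}
\begin{gathered}
\|\psi\|\leq e^{3\lambda^\theta}\|(A_\eta+\Lambda[\eta])\psi\|\\
\text{for all }\psi\in\mathcal D,\quad\lambda\geq\lambda_0,\quad|\zeta|\leq\lambda^\theta,\quad\Lambda\in\mathcal L\cap[0,\lambda^\theta].
\end{gathered}
\end{equation}
Let $U=B\times\{|t|<1\}\times\{|y|<1\}$. The first proposition adapts the closed graph argument of \cite{M80}, and it holds for every $V$.

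\begin{proposition}\label{necessary}
Let $s>1$ and $0<\theta<1/s$. Assume that every $u\in L^2(U)$ with $P_Vu=0$ is of class $G^s$ in some neighborhood of the origin. Then \eqref{E} holds for some $\lambda_0$.
\end{proposition}

\begin{proof}
The solutions form a closed subspace $\mathcal K$ of $L^2(U)$. It is the union of the closed, convex, symmetric sets
$$
\{u\in\mathcal K:\|\partial_{y_1}^ju\|_{L^2(U/n)}\leq n^{j+1}j!^s\text{ for all }j\},\qquad n=1,2,\dots
$$
By Baire's theorem there are $n$ and $C$ such that
$$
\|\partial_{y_1}^ju\|_{L^2(U/n)}\leq C^{j+1}j!^s\|u\|_{L^2(U)},\qquad u\in\mathcal K,\quad j\geq0 .
$$
Put $B'=B/n$ and $U'=B'\times\{|t|<1/n\}$. Choose $\chi\in G^s(\R^2)$ supported in $|y|<1/n$, with integral $1$, and define
$$
\mathcal Fu(x)=\int e^{-i\eta\cdot y}\chi(y)u(x,y)\,dy .
$$
Notice that $|e^{\pm i\eta\cdot y}|\leq e^{\lambda^\theta}$ on $U$. Integrating by parts $j$ times in $y_1$ and optimizing in $j$, we find $c_1>0$ such that
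\begin{equation}\label{decay}
\|\mathcal Fu\|_{L^2(U')}\leq Ce^{\lambda^\theta-c_1\lambda^{1/s}}\|u\|_{L^2(U)},\qquad u\in\mathcal K .
\end{equation}

Let $\Lambda\in\mathcal L$, $\Lambda\leq\lambda^\theta$. The operator $H_\eta=-\Delta_t+[\eta]^2\sum\mathfrak p_ht_h^2$ has an eigenfunction $\mathsf h$ with eigenvalue $\Lambda[\eta]$. It is a product of Hermite functions of $(\sqrt{\mathfrak p_h}[\eta])^{1/2}t_h$, and it is rapidly decreasing because $\re[\eta]>0$. We normalize it in $L^2(\R^r)$. Taking the real part of $\langle H_\eta\mathsf h,\mathsf h\rangle$ gives
$$
\int|t|^2|\mathsf h|^2dt\leq C\Lambda/\lambda\leq C\lambda^{\theta-1}.
$$
So $\|\mathsf h\|_{L^2(|t|<1/n)}\geq1/2$ for large $\lambda$.

Given $\psi\in\mathcal D$, put $f=(A_\eta+\Lambda[\eta])\psi$ and $u_1=e^{i\eta\cdot y}\psi\,\mathsf h$. Then $P_Vu_1=e^{i\eta\cdot y}f\,\mathsf h$. Poincar\'e's inequality in the variable $p_{01}$ gives $\|\varphi\|_{L^2}\leq C\|P_V\varphi\|_{L^2}$ for $\varphi\in C_0^\infty(U)$. By the Hahn--Banach theorem there is $u_2\in L^2(U)$ with
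$$
P_Vu_2=P_Vu_1,\qquad\|u_2\|_{L^2(U)}\leq Ce^{\lambda^\theta}\|f\| .
$$
Now $\mathcal Fu_1=\psi\,\mathsf h$, and \eqref{decay} applies to $u_1-u_2$. Therefore
\begin{equation}\label{inside}
\|\psi\|_{L^2(B')}\leq Ce^{2\lambda^\theta}\big(\|f\|+e^{-c_1\lambda^{1/s}}\|\psi\|\big).
\end{equation}

It remains to estimate $\psi$ outside $B'$. The operator $A_\eta$ is a sum of terms $(L+ia)^2$, where $L$ is symmetric, of order at most one, and $a$ is a real function with $|a|\leq C|\zeta|$. One of these terms is $(\lambda\varrho^k)^2$. Since
$$
\re\langle(L+ia)^2\psi,\psi\rangle=\|L\psi\|^2-\|a\psi\|^2
$$
and $\re[\eta]>0$, we obtain
$$
\lambda^2\|\varrho^k\psi\|^2\leq C\lambda^{2\theta}\|\psi\|^2+\|f\|\,\|\psi\| .
$$
As $\varrho\geq n^{-2}$ outside $B'$, this gives $\|\psi\|\leq2\|\psi\|_{L^2(B')}+\|f\|$ for large $\lambda$. Insert \eqref{inside} and absorb its last term, using $\theta<1/s$. The result is \eqref{E}.
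\end{proof}

The next argument derives a bound on a speed of propagation from resolvent bounds. It is related to the use of Chebyshev polynomials in \cite{Ca} and of the Phragm\'en--Lindel\"of principle in \cite{CS}.

\begin{proposition}\label{fails}
Assume the hypotheses of Theorem \ref{Th3} \textup{ii)}, and let $1/s_*<\theta<1$. Then \eqref{E} is false for every $\lambda_0$.
\end{proposition}

\begin{proof}
Suppose that \eqref{E} holds. Take $\lambda$ large, with $\delta,\gamma,E,\Psi$ as in Proposition \ref{quasi}. Let $N$ be the integer part of $(\lambda\gamma^{-1}\log\lambda)^{2/(2r-1)}$, and let $M=N^r$. Since $\lambda/\gamma=\lambda^{(k+c)/2k}$, we have
\begin{equation}\label{NM}
MN^{-1/2}\asymp\lambda\gamma^{-1}\log\lambda,\qquad M\leq\lambda^{1/s_*}(\log\lambda)^2 .
\end{equation}
Lemma \ref{rational} provides $\Lambda_1,\dots,\Lambda_M\in\mathcal L$ and a function $\Theta$ such that
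$$
\cos\Theta(\tau)=(-1)^M+\sum_{j=1}^M\frac{c_j}{\tau+\Lambda_j},\qquad\tau\geq0 .
$$
By \eqref{NM}, for large $\lambda$ we have $\Lambda_j\leq CN\leq\lambda^\theta$ and $\sum|c_j|\leq N^{CM}\leq e^{\lambda^\theta}$.

Put $\mathcal A(\zeta)=[\eta]^{-1}A_\eta$. By \eqref{E} and the Fredholm alternative, each $\mathcal A(\zeta)+\Lambda_j$ is invertible for $|\zeta|\leq\lambda^\theta$, with inverse of norm at most $2\lambda e^{3\lambda^\theta}$. Hence
$$
F(\zeta)=(-1)^M+\sum_{j=1}^Mc_j(\mathcal A(\zeta)+\Lambda_j)^{-1}
$$
is holomorphic in this disc and satisfies $\|F(\zeta)\|\leq e^{5\lambda^\theta}$ there. For real $\zeta$, the spectral theorem gives $F(\zeta)=\cos\Theta(\mathcal A(\zeta))$, so that $\|F(\zeta)\|\leq1$. Lemma \ref{twoconst} now yields
\begin{equation}\label{lip}
\|F(\zeta_1)-F(\zeta_2)\|\leq C|\zeta_1-\zeta_2|,\qquad\zeta_1,\zeta_2\in[0,1],
\end{equation}
with $C$ independent of $\lambda$.

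We test \eqref{lip} on $\Psi$. Put $\tau(\zeta)=E(\zeta)/\lambda$, so that $\tau(\zeta)\asymp1$ on $[0,1]$. Since $[\eta]^{-1}=\lambda^{-1}+O(\lambda^{-3})$ there, Proposition \ref{quasi} gives
$$
\|(\mathcal A(\zeta)-\tau(\zeta))\Psi\|\leq C\delta\gamma/\lambda .
$$
By the spectral theorem, Lemma \ref{rational} ii) and \eqref{NM},
\begin{equation}\label{almost}
\|F(\zeta)\Psi-\cos\Theta(\tau(\zeta))\Psi\|\leq CMN^{-1/2}\delta\gamma/\lambda\leq C\delta\log\lambda .
\end{equation}
The same lemma gives
$$
\frac{d}{d\zeta}\Theta(\tau(\zeta))\asymp MN^{-1/2}\gamma/\lambda\asymp\log\lambda,\qquad0\leq\zeta\leq1 .
$$
So there are points $\zeta_\pm\in[0,C/\log\lambda]$ at which $\cos\Theta(\tau(\zeta_\pm))=\pm1$. Combining \eqref{lip} and \eqref{almost}, we get
$$
2\leq\frac{C}{\log\lambda}+C\delta\log\lambda .
$$
This is false for large $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th3} \textup{ii)}]
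Choose $\theta$ with $1/s_*<\theta<1/s$. By the two propositions, some solution $u\in L^2(U)$ of $P_Vu=0$ is not of class $G^s$ in any neighborhood of the origin. It is smooth by \cite{H67}.
\end{proof}

\section{Analytic regularity in the presence of a time function}\label{S4}

In this section we prove Theorem \ref{Th3} i). We estimate $u$ along vector fields that commute well with $P_V$, as in the global argument of \cite{Ta76}. Our fields vanish on the boundary of a disc in the $y$-plane, so no cutoff in $y$ is needed.

The operator $P_V$ is elliptic for $x\neq0$ and invariant under translations in $y$. It therefore suffices to consider a distribution $u$ such that $P_Vu$ is analytic near the origin. By \cite{H67}, $u$ is smooth there. Subtracting an analytic solution given by the Cauchy--Kovalevskaya theorem, we may assume that $P_Vu=0$. We may also take $u$ real. Notice that $u$ is analytic where $x\neq0$.

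\subsection*{Removing the drift}
For $q_0\neq0$ put $G(q)=q_0^bg(v)$, where $v=(q_1,\dots,q_m)/q_0$. By \eqref{time}, a derivative of $G$ of order $j\leq2$ is
$$
O\big(|q_0|^{b-j}(1+|v|)^{b-5+j}\big)=O\big(|q_0|^{5-2j}|q|^{b-5+j}\big).
$$
Thus $G$ extends by zero to a $C^2$ function, and
$$
\widetilde VG=q_0^{d+b},\qquad|\nabla G(q)|\leq C|q|\quad\text{near }0.
$$
Take $y_2-G(q)$ and $p_{l2}-\partial_lG(q)$ as new coordinates in place of $y_2$ and $p_{l2}$, and keep the old names. This $C^1$ change of variables preserves the Lebesgue measure, the origin, the set $\{x=0\}$ and the fields $\partial_p,\partial_t,\partial_y$. In the new coordinates $u$ and all its $(p,y)$-derivatives are $C^1$.

From now on $Y_l$ and $\widetilde V$ denote the fields given by the formulas of the Introduction in the new coordinates. The old fields $Y_l$ and $X$ then become
$$
Y_l-\sum_{l'}(\partial_l\partial_{l'}G)\,\partial_{p_{l'2}},\qquad
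\widetilde V-\sum_{l'}(\widetilde V\partial_{l'}G)\,\partial_{p_{l'2}} .
$$
Let $F_1,\dots,F_{J'}$ be the list of the polynomial, divergence free fields
$$
\partial_{p_{lj}},\quad Y_l,\quad\widetilde V,\quad\partial_{t_h},\quad t_h\partial_{y_j},\quad\mathfrak m\,\partial_{y_j},
$$
where $\mathfrak m$ runs over the monomials of degree $2k$ in $(q,p)$. Let $F_0$ be the identity. For a matrix of functions $\mathbf a$ write
$$
L_{\mathbf a}=\sum_{\mu,\mu'=0}^{J'}F_\mu^*\,\mathbf a_{\mu\mu'}F_{\mu'},
$$
in the sense of distributions.

Near $0$ we have $\partial_lG=\sum_{l'}q_{l'}G_{ll'}(q)$, with the bounded functions $G_{ll'}=q_{l'}|q|^{-2}\partial_lG$. So the old function $\varrho$ is a quadratic form in the new $(q,p)$ with bounded coefficients depending on $q$, and it is comparable to $|q|^2+|p|^2$. It follows that each field occurring in $P_V$ is a combination of the $F_\mu$, $\mu\geq1$, with bounded coefficients depending only on $q$. Conversely, each $F_\mu$, $\mu\geq1$, is a combination of those fields with bounded coefficients. Hence our equation reads $L_{\mathbf a}u=0$, where $\mathbf a=\mathbf a(q)$ is bounded and measurable and, for real $\varphi\in C^1$,
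\begin{equation}\label{coercive}
\sum_{\mu,\mu'}\mathbf a_{\mu\mu'}F_\mu\varphi\,F_{\mu'}\varphi\geq C^{-1}\sum_{\mu\geq1}(F_\mu\varphi)^2 .
\end{equation}

\subsection*{The commuting fields}
To a polynomial map $\varphi=(\varphi_1,\varphi_2)$ of the variables $y$ we associate the field
$$
Z_\varphi=\sum_j\varphi_j\partial_{y_j}+\sum_{l,j}(Y_l\varphi_j)\,\partial_{p_{lj}} .
$$
It involves only the variables $(p,y)$, and it commutes with $\widetilde V$ and $\partial_t$. Its commutators with $\partial_{p_{lj}}$ and $Y_l$ are combinations of the fields $\partial_p$; for $Y_l$ this holds because $Z_\varphi p_{lj}=Y_l\varphi_j$. Moreover $Z_\varphi\mathfrak m$ is a combination of monomials of degree $2k$ in $(q,p)$, with coefficients depending on $y$. Consequently, for $Z=Z_\varphi$ and $\mu\geq1$,
$$
[Z,F_\mu]=\sum_{\mu'\geq1}e_{\mu\mu'}F_{\mu'},\qquad
[Z,F_\mu^*]=\sum_{\mu'\geq1}\big(F_{\mu'}^*\,e_{\mu\mu'}+F_{\mu'}(e_{\mu\mu'})\big),
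$$
with polynomial coefficients $e_{\mu\mu'}$. Therefore
\begin{equation}\label{comm}
[Z,L_{\mathbf b}]=L_{\mathcal D_Z\mathbf b},\qquad\mathcal D_Z\mathbf b=Z\mathbf b+\mathcal M_Z\mathbf b,
\end{equation}
where $\mathcal M_Z$ is a linear map on matrices with polynomial coefficients. This holds for every $\mathbf b$ which is polynomial in $(p,y)$ with bounded measurable coefficients depending on $(q,t)$.

Fix a small $R>0$, and put $U_R=\{|x|<R,\ |y|<R\}$ and $\mathsf w=(R^2-|y|^2)^2$. With $\mathbf e_1,\mathbf e_2$ the standard basis of $\R^2$, we use the six fields
$$
Z_j=Z_{\mathsf w\mathbf e_j},\qquad Z_{j'j}=Z_{y_{j'}\mathsf w\mathbf e_j},\qquad j,j'=1,2 .
$$
All of them vanish on $|y|=R$. For a word $I$ of length $|I|$ in these six fields, let $Z_I$ be the corresponding product. Fix $\chi\in C_0^\infty(\{|x|<R\})$, with $0\leq\chi\leq1$ and $\chi=1$ for $|x|\leq R/2$.

\begin{lemma}\label{words}
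There is $C_2$ such that, for all $N\geq0$,
$$
\mathsf e_N:=\max_{|I|=N}\sum_{\mu=0}^{J'}\|\chi F_\mu Z_Iu\|_{L^2(U_R)}\leq C_2^{N+1}N!\,.
$$
\end{lemma}

\begin{proof}
The compact set $\supp d\chi\times\{|y|\leq R\}$ lies in $x\neq0$, where $u$ is analytic in the original coordinates. Our change of variables is a translation in $(p,y)$ for each fixed $q$. So $u$ extends as a bounded holomorphic function of $(p,y)$ to a complex neighborhood of this set, uniformly in $(q,t)$. By Lemma \ref{cauchy}, on this set
$$
|Z_Iu|\leq\beta_N:=C_1^{N+1}N!,\qquad|I|=N .
$$

Apply $Z_I$ to the equation $L_{\mathbf a}u=0$ and use \eqref{comm} repeatedly. We get
\begin{equation}\label{leibniz}
L_{\mathbf a}Z_Iu=-\sum_{\emptyset\neq K\subset I}L_{\mathbf a_K}Z_{I\setminus K}u,
\end{equation}
where $K$ runs over the subwords of $I$, and $\mathbf a_K$ is obtained by applying to $\mathbf a$ the operators $\mathcal D_Z$ with $Z$ in $K$. By Lemma \ref{cauchy}, after increasing $C_1$, we have $|\mathbf a_K|\leq C_1^{|K|}|K|!$ on $U_R$ for $K\neq\emptyset$.

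For $N\geq1$ the function $\chi^2Z_Iu$ is $C^1$ and vanishes on $\partial U_R$. We may thus pair it with \eqref{leibniz} over $U_R$ without boundary terms. The absolute value of the term of index $K$ is at most
$$
CC_1^{|K|}|K|!\;\mathsf e_{N-|K|}(\mathsf e_N+\beta_N).
$$
By \eqref{coercive}, the left hand side is at least
$$
C^{-1}\sum_{\mu\geq1}\|\chi F_\mu Z_Iu\|^2-C\mathsf e_N\beta_N .
$$
The missing term $\mu=0$ is supplied by Poincar\'e's inequality, which gives
$$
\|\chi Z_Iu\|\leq C\|\chi\partial_{p_{01}}Z_Iu\|+C\beta_N .
$$
Choosing $I$ so that the maximum defining $\mathsf e_N$ is attained, we obtain
$$
\mathsf e_N^2\leq C(\mathsf e_N+\beta_N)\Big(\beta_N+\sum_{n=1}^N\binom NnC_1^nn!\,\mathsf e_{N-n}\Big).
$$
Whether $\mathsf e_N\leq\beta_N$ or not, this implies
$$
\frac{\mathsf e_N}{N!}\leq C'\Big(C_1^{N+1}+\sum_{n=1}^NC_1^n\frac{\mathsf e_{N-n}}{(N-n)!}\Big).
$$
The lemma follows by induction, if $C_2\geq\mathsf e_0$ is large compared with $C'C_1$.
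\end{proof}

\begin{proof}[Proof of Theorem \ref{Th3} \textup{i)}]
Put $\mathsf R_{j'j}=\sum_lp_{lj'}\partial_{p_{lj}}$. Then
$$
Z_j=\mathsf w\,\partial_{y_j}+\sum_{j'}(\partial_{y_{j'}}\mathsf w)\mathsf R_{j'j},\qquad
Z_{j'j}=y_{j'}Z_j+\mathsf w\,\mathsf R_{j'j} .
$$
Hence $\partial_{y_j}=\sum_Zf_Z(y)Z$, where $Z$ runs over our six fields and the $f_Z$ are analytic in $|y|<R$. We iterate the identity
$$
\partial_{y_j}(fZ_Iu)=(\partial_{y_j}f)Z_Iu+\sum_Zff_Z\,ZZ_Iu .
$$
This writes $\partial_{y_j}^Nu$ as a sum of at most $7^N$ terms $f(y)Z_Iu$. In each term $f$ is obtained from $1$ by $|I|$ multiplications by functions $f_Z$ and $N-|I|$ differentiations. Lemma \ref{cauchy} gives $|f|\leq C^N(N-|I|)!$ for $|y|\leq R/2$. By Lemma \ref{words},
\begin{equation}\label{yanalytic}
\|\partial_{y_j}^Nu\|_{L^2(U_{R/2})}\leq C^{N+1}N!,\qquad j=1,2 .
\end{equation}
The same estimate holds near the origin in the original coordinates, to which we now return.

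Take cutoff functions $\chi_N$, supported in this neighborhood and equal to $1$ in a fixed smaller one, such that $|\partial^\alpha\chi_N|\leq C(CN)^{|\alpha|}$ for $|\alpha|\leq N$. Then \eqref{yanalytic} gives
$$
|\eta_j|^N|\widehat{\chi_Nu}(\xi,\eta)|\leq C^{N+1}N^N .
$$
So the analytic wave front set $WF_A(u)$ contains no covector over the origin with $\eta\neq0$. On the other hand $WF_A(u)\subset\Char P_V$, by \cite[Theorem 8.6.1]{H}. In view of \eqref{char}, $u$ is analytic near the origin.
\end{proof}

\section{Proof of Theorems \ref{Th1} and \ref{Th2}}\label{S5}

Let $Q$ be a real polynomial on $\R^\ell$ of degree at most $d$, where $d\geq2$. Consider the variables
$$
v=(a,w,z,u)\in\R^\ell\times\C\times\C^\ell\times\R^{\ell+1}=\R^m,\qquad m=4\ell+3 .
$$
Let $V_Q$ be the vector field of the system
\begin{equation}\label{VQ}
\begin{gathered}
\dot a=0,\qquad\dot w=iw,\qquad\dot u_0=Q(a),\\
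\dot z_j=i(a_j+\re w)z_j,\qquad\dot u_j=\re z_j-1,\qquad1\leq j\leq\ell .
\end{gathered}
\end{equation}
It is divergence free and has degree at most $d$. Its coefficients are integers when those of $Q$ are. The solution starting from $(a,w,z,u)$ satisfies
\begin{equation}\label{flow}
w(\tau)=we^{i\tau},\qquad z_j(\tau)=z_j\exp\big(ia_j\tau+i\im(we^{i\tau}-w)\big).
\end{equation}

\begin{lemma}\label{encode}
\begin{itemize}
\item[i)] Assume that $|Q(a)|\geq c_0(1+|a|)^{-\beta}$ for all $a\in\Z^\ell$, where $c_0>0$ and $\beta\geq0$ is an integer. Then $V_Q$ has a time function \eqref{time} with $b=11d+6\beta+6$.
\item[ii)] If $Q$ has a zero in $\Z^\ell$, then $V_Q$ has a nonconstant periodic orbit whose Floquet multipliers all equal $1$.
\end{itemize}
\end{lemma}

\begin{proof}
i) Put $\varepsilon_j=e^{2\pi ia_j}-1$ and $I_j(v)=\int_0^{2\pi}z_j(\tau)\,d\tau$. Then
$$
V_QI_j=z_j(2\pi)-z_j(0)=\varepsilon_jz_j .
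$$
Define
$$
\mathcal N=Q(a)u_0+\sum_{j=1}^\ell\big(\re(\bar\varepsilon_jI_j)-|\varepsilon_j|^2u_j\big),\qquad
\mathcal Q=Q(a)^2+\sum_{j=1}^\ell|\varepsilon_j|^2 .
$$
By \eqref{VQ} we have $V_Q\mathcal N=\mathcal Q$ and $V_Q\mathcal Q=0$.

Let $a^*$ be a point of $\Z^\ell$ nearest to $a$. Since $|\varepsilon_j|=2|\sin\pi a_j|\geq4|a_j-a_j^*|$, we get
$$
C^{-1}(1+|a|)^{-\beta}\leq|Q(a^*)|\leq|Q(a)|+C(1+|a|)^d|a-a^*|\leq C'(1+|a|)^d\mathcal Q^{1/2}.
$$
Thus $1/\mathcal Q\leq C(1+|v|)^{2(d+\beta)}$, and $g=\mathcal N/\mathcal Q$ is a smooth solution of $V_Qg=1$.

The exponent in \eqref{flow} is purely imaginary, so every derivative of $I_j$ is $O(1+|z|)$. Hence the derivatives of $\mathcal N$ and $\mathcal Q$ are $O((1+|v|)^{d+1})$ and $O((1+|v|)^{2d})$ respectively. The derivatives of $g$ of order at most two therefore grow with exponent at most
$$
(d+1)+4d+6(d+\beta)=b-5 .
$$

ii) Let $a\in\Z^\ell$ be a zero of $Q$, and take $w=1$. By \eqref{flow}, $z_j(\tau)$ is $2\pi$-periodic, with mean value
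$$
\frac{z_j}{2\pi}\int_0^{2\pi}e^{i(a_j\tau+\sin\tau)}d\tau=z_jJ_{-a_j}(1),
$$
where $J_n$ is the Bessel function. We have $J_{-n}=(-1)^nJ_n$. For $n\geq0$ the number
$$
J_n(1)=\sum_{l\geq0}\frac{(-1)^l}{2^{2l+n}\,l!\,(l+n)!}
$$
is positive, since the series alternates and its terms decrease strictly in absolute value. Choose $z_j=1/J_{-a_j}(1)$. Then all the $u_j(\tau)$, $0\leq j\leq\ell$, are $2\pi$-periodic, and we have an orbit of minimal period $2\pi$.

The time $2\pi$ map has the form
$$
(a,w,z,u)\mapsto\big(a,\,w,\,(e^{2\pi ia_j}z_j)_j,\,u+\Phi(a,w,z)\big).
$$
Where $a\in\Z^\ell$, its differential is block triangular with identity blocks on the diagonal. So all the multipliers equal $1$.
\end{proof}

For instance, the polynomial $Q=a_1-\kappa$ gives, with $r=2$ and $k$ large, a family of operators on $\R^{28}$ which are analytic hypoelliptic exactly when $\kappa\notin\Z$.

\begin{proof}[Proof of Theorem \ref{Th1}]
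We use the theorem of Davis, Putnam, Robinson and Matiyasevich, \cite{Mat}, \cite{DMR}. It provides a polynomial $Q_0$ over $\Z$ such that a positive integer $a_0$ belongs to $S$ if and only if $Q_0(a_0,a')=0$ for some integer vector $a'$. Following Putnam, put
$$
\Pi=a_0\big(1-Q_0(a_0,a')^2\big),\qquad\text{where }a_0=1+a_1^2+a_2^2+a_3^2+a_4^2 .
$$
By Lagrange's four square theorem, $S$ is the set of the positive values taken by $\Pi$ at integer points.

Let $Q_\kappa=\Pi-\kappa$, $d=\max(2,\deg\Pi)$ and $b=11d+6$. Choose $r$ and $k\geq3(c+1)$ so large that $s_*>s$, and let $P_\kappa=P_{V_{Q_\kappa}}$. The parameter $\kappa$ occurs only in the field $X$, and it enters linearly. So $P_\kappa$ has the form \eqref{Pk}, with polynomial coefficients over $\Z$. Property i) follows from \eqref{char}.

If $\kappa>0$ and $\kappa\notin S$, then $\kappa$ is at a positive distance from $\Pi(\Z^\ell)$, which is a subset of $\Z$. Lemma \ref{encode} i), with $\beta=0$, and Theorem \ref{Th3} i) give ii). If $\kappa\in S$, then $Q_\kappa$ has an integer zero. Lemma \ref{encode} ii) and Theorem \ref{Th3} ii) give iii).
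\end{proof}

\begin{proof}[Proof of Theorem \ref{Th2}]
Let
$$
Q_\kappa(a)=a_5-\kappa(1+a_1^2+a_2^2+a_3^2+a_4^2).
$$
Take $d=2$, $\beta=4$, $b=52$, $r=2$ and $k=3(c+1)$, and let $P_\kappa=P_{V_{Q_\kappa}}$. As before, this family has the form \eqref{Pk} and satisfies i).

Suppose that $|n\kappa-n'|\geq c_\kappa n^{-2}$, with $c_\kappa>0$, for all integers $n\geq1$ and $n'$. Then Lemma \ref{encode} i) applies, and $P_\kappa$ is analytic hypoelliptic. This condition holds for almost every $\kappa$ by the Borel--Cantelli lemma, and for every irrational algebraic $\kappa$ by Roth's theorem.

Fix $s$ and $\theta$ with $1/s_*<\theta<1/s<1$. For $n\geq2$, let $\mathcal E_n$ be the set of those $\kappa$ for which \eqref{E} holds with $\lambda_0=n$. This set is closed, because $A_\eta\psi$ depends continuously on $\kappa$ for fixed $\psi$ and $\eta$. If $\kappa$ is rational, then $Q_\kappa$ has an integer zero. So Lemma \ref{encode} ii) and Proposition \ref{fails} show that $\mathcal E_n$ contains no rational number. In particular it is nowhere dense.

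Finally, if $P_\kappa$ is analytic hypoelliptic near the origin, then $\kappa\in\bigcup_n\mathcal E_n$ by Proposition \ref{necessary}. This completes the proof.
\end{proof}

\section{Appendix}

\subsection{On a special rational function}

The function below is a Chebyshev--Markov rational cosine, see \cite{BE}. Its poles are chosen at the negatives of points of the set $\mathcal L$ of Section \ref{S3}.

\begin{lemma}\label{rational}
Let $N\geq2$ and $M=N^r$. Let $\Lambda_1,\dots,\Lambda_M$ be the numbers $\sum_h\sqrt{\mathfrak p_h}(2n_h+1)$ with integers $N\leq n_h<2N$, so that $\Lambda_j\asymp N$. Put
$$
\Theta(\tau)=2\sum_{j=1}^M\arctan\sqrt{\tau/\Lambda_j},\qquad\tau\geq0 .
$$
The following statements hold with constants independent of $N$.
\begin{itemize}
\item[i)] $\cos\Theta(\tau)=(-1)^M+\sum_jc_j(\tau+\Lambda_j)^{-1}$, where $\sum_j|c_j|\leq N^{CM}$.
\item[ii)] For $\tau_0$ in a fixed compact subset of $(0,\infty)$ and all $\tau\geq0$,
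$$
\Theta'(\tau_0)\asymp MN^{-1/2},\qquad|\Theta(\tau)-\Theta(\tau_0)|\leq CMN^{-1/2}|\tau-\tau_0| .
$$
\end{itemize}
\end{lemma}

\begin{proof}
The square roots of distinct primes are linearly independent over $\mathbb Q$. So for $j\neq j'$ the difference $\Lambda_j-\Lambda_{j'}$ is a nonzero algebraic integer. Its degree is at most $2^r$, and its conjugates are bounded by $CN$. As its norm is a nonzero integer, we obtain
\begin{equation}\label{sep}
|\Lambda_j-\Lambda_{j'}|\geq(CN)^{-2^r}.
\end{equation}
Since $e^{2i\arctan\sqrt{\tau/\Lambda}}=(\sqrt\Lambda+i\sqrt\tau)^2/(\Lambda+\tau)$, we have
$$
\cos\Theta(\tau)=\frac{\prod_j(\sqrt{\Lambda_j}+i\sqrt\tau)^2+\prod_j(\sqrt{\Lambda_j}-i\sqrt\tau)^2}{2\prod_j(\tau+\Lambda_j)} .
$$
The numerator is even in $\sqrt\tau$, hence a polynomial in $\tau$, and the quotient tends to $(-1)^M$ at infinity. The poles are simple. At $\tau=-\Lambda_j$ the numerator is bounded by $(CN)^M$. Together with \eqref{sep}, this bounds the residues and proves i).

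For ii), use the formula
$$
\Theta'(\tau)=\sum_j\frac{\sqrt{\Lambda_j}}{\sqrt\tau\,(\Lambda_j+\tau)}
$$
and the inequalities
$$
|\Theta(\tau)-\Theta(\tau_0)|\leq2\sum_j\Lambda_j^{-1/2}|\sqrt\tau-\sqrt{\tau_0}|,\qquad
|\sqrt\tau-\sqrt{\tau_0}|\leq\frac{|\tau-\tau_0|}{\sqrt{\tau_0}}.\qedhere
$$
\end{proof}

\subsection{Technical lemmas}

\begin{lemma}\label{floquet}
Near a nonconstant periodic orbit of minimal period $T$ whose Floquet multipliers all equal $1$, there are smooth coordinates in which $V$ has the form \eqref{normal}.
\end{lemma}

\begin{proof}
The normal bundle of the orbit is orientable, hence trivial. In tubular coordinates, with $\vartheta$ equal to the time along the orbit, \eqref{normal} holds with a periodic matrix $\mathsf B(\vartheta)$ in place of $\mathsf N$. Let $\Phi$ solve $\Phi'=\mathsf B\Phi$, $\Phi(0)=\mathrm{Id}$. The matrix $\Phi(T)$ is unipotent, so it equals $e^{T\mathsf N}$ with $\mathsf N$ real and nilpotent. The periodic substitution $\sigma\mapsto\Phi(\vartheta)e^{-\vartheta\mathsf N}\sigma$ replaces $\mathsf B$ by $\mathsf N$. A constant change of basis then makes $\mathsf N$ strictly upper triangular.
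\end{proof}

\begin{lemma}\label{twoconst}
Let $\rho\geq4$, and let $F$ be an operator valued function, holomorphic in $|\zeta|<\rho$. Assume that $\|F\|\leq e^{C_0\rho}$ in this disc and that $\|F\|\leq1$ on its real diameter. Then $\|F'(\zeta)\|\leq e^{4C_0}$ for $0\leq\zeta\leq1$.
\end{lemma}

\begin{proof}
In the upper half disc, the harmonic measure of the semicircle is
$$
\frac2\pi\arctan\frac{2\rho\im\zeta}{\rho^2-|\zeta|^2},
$$
which is at most $2\im\zeta/\rho$ for $|\zeta|\leq\rho/2$. The lower half disc is symmetric. Since $\log\|F\|$ is subharmonic, we get $\|F(\zeta)\|\leq e^{2C_0|\im\zeta|}$ for $|\zeta|\leq\rho/2$. Cauchy's inequality on circles of radius $1$ gives the conclusion.
\end{proof}

\begin{lemma}\label{cauchy}
Let $K\subset\R^n$ be compact, and let $K_\rho$ be its complex $\rho$-neighborhood. Let $\mathcal D_1,\dots,\mathcal D_N$ be matrix differential operators of order at most one, whose coefficients are holomorphic and bounded by $C_0$ in $K_\rho$. Assume that at most $l$ of them have order one, where $l\leq N$. Then, for $f$ holomorphic in $K_\rho$,
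$$
\sup_K|\mathcal D_1\cdots\mathcal D_Nf|\leq C^Nl!\,\sup_{K_\rho}|f| .
$$
The constant $C$ depends only on $C_0$, $\rho$, $n$ and the size of the matrices.
\end{lemma}

\begin{proof}
At each operator of order one, shrink the neighborhood by $\rho/(l+1)$ and apply Cauchy's inequality. This costs a factor $C(l+1)$, while each remaining operator costs a factor $C$. Finally, $(l+1)^l\leq e^ll!$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC} P. Albano, A. Bove and G. Chinni, \emph{Minimal microlocal Gevrey regularity for ``sums of squares''}, Int. Math. Res. Not. (2009), no. 12, 2275--2302.

\bibitem{ABM} P. Albano, A. Bove and M. Mughetti, \emph{Analytic hypoellipticity for sums of squares and the Treves conjecture}, J. Funct. Anal. \textbf{274} (2018), 2725--2753.

\bibitem{BG} M. S. Baouendi and C. Goulaouic, \emph{Nonanalytic-hypoellipticity for some degenerate elliptic operators}, Bull. Amer. Math. Soc. \textbf{78} (1972), 483--486.

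\bibitem{BE} P. Borwein and T. Erd\'elyi, \emph{Polynomials and polynomial inequalities}, Springer, 1995.

\bibitem{BM17} A. Bove and M. Mughetti, \emph{Analytic hypoellipticity for sums of squares and the Treves conjecture, II}, Anal. PDE \textbf{10} (2017), 1613--1635.

\bibitem{BM20} A. Bove and M. Mughetti, \emph{Analytic regularity for solutions to sums of squares: an assessment}, Complex Anal. Synerg. \textbf{6} (2020).

\bibitem{BM26} A. Bove and M. Mughetti, \emph{Gevrey regularity for a sum of two squares in two variables}, arXiv:2610.35427.

\bibitem{Ca} T. K. Carne, \emph{A transmutation formula for Markov chains}, Bull. Sci. Math. \textbf{109} (1985), 399--405.

\bibitem{Ch} G. Chinni, \emph{On the sharp Gevrey regularity for a generalization of the M\'etivier operator}, arXiv:2201.09446.

\bibitem{C} M. Christ, \emph{Hypoellipticity: geometrization and speculation}, arXiv:math/9801142.

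\bibitem{CS} T. Coulhon and A. Sikora, \emph{Gaussian heat kernel upper bounds via the Phragm\'en--Lindel\"of theorem}, Proc. London Math. Soc. \textbf{96} (2008), 507--544.

\bibitem{DMR} M. Davis, Yu. Matiyasevich and J. Robinson, \emph{Hilbert's tenth problem. Diophantine equations: positive aspects of a negative solution}, Proc. Sympos. Pure Math. \textbf{28} (1976), 323--378.

\bibitem{DZ} M. Derridj and C. Zuily, \emph{Sur la r\'egularit\'e Gevrey des op\'erateurs de H\"ormander}, J. Math. Pures Appl. \textbf{52} (1973), 309--336.

\bibitem{GW} S. J. Greenfield and N. R. Wallach, \emph{Global hypoellipticity and Liouville numbers}, Proc. Amer. Math. Soc. \textbf{31} (1972), 112--114.

\bibitem{Ha} N. Hanges, \emph{Remarks on analytic hypoellipticity}, Resenhas IME-USP \textbf{5} (2002), no. 3, 159--169.

\bibitem{H67} L. H\"ormander, \emph{Hypoelliptic second order differential equations}, Acta Math. \textbf{119} (1967), 147--171.

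\bibitem{H} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, 2nd ed., Springer, 1990.

\bibitem{Mat} Yu. Matiyasevich, \emph{Hilbert's tenth problem}, MIT Press, 1993.

\bibitem{M80} G. M\'etivier, \emph{Une classe d'op\'erateurs non hypoelliptiques analytiques}, Indiana Univ. Math. J. \textbf{29} (1980), 823--860.

\bibitem{M81} G. M\'etivier, \emph{Non-hypoellipticit\'e analytique pour $D_x^2+(x^2+y^2)D_y^2$}, C. R. Acad. Sci. Paris S\'er. I \textbf{292} (1981), 401--404.

\bibitem{Ra} J. V. Ralston, \emph{On the construction of quasimodes associated with stable periodic orbits}, Comm. Math. Phys. \textbf{51} (1976), 219--242.

\bibitem{Ri} D. Richardson, \emph{Some undecidable problems involving elementary functions of a real variable}, J. Symbolic Logic \textbf{33} (1968), 514--520.

\bibitem{SLL} I. O. Shevchenko, J. Liu and X. Liu, \emph{Global asymptotic stability of homogeneous polynomial vector fields is undecidable}, arXiv:2610.12434.

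\bibitem{Ta76} D. S. Tartakoff, \emph{On the global real analyticity of solutions to $\Box_b$ on compact manifolds}, Comm. Partial Differential Equations \textbf{1} (1976), 283--311.

\bibitem{Ta80} D. S. Tartakoff, \emph{The local real analyticity of solutions to $\Box_b$ and the $\bar\partial$-Neumann problem}, Acta Math. \textbf{145} (1980), 177--204.

\bibitem{Tr78} F. Treves, \emph{Analytic hypo-ellipticity of a class of pseudodifferential operators with double characteristics and applications to the $\bar\partial$-Neumann problem}, Comm. Partial Differential Equations \textbf{3} (1978), 475--642.

\bibitem{Tr99} F. Treves, \emph{Symplectic geometry and analytic hypo-ellipticity}, Differential equations: La Pietra 1996, Proc. Sympos. Pure Math. \textbf{65} (1999), 201--219.

\end{thebibliography}

\end{document}
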